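\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Peh{\mathcal{P}}
\def\Nc{\mathcal{N}}
\def\Cc{\mathcal{C}}
\def\Tc{\mathcal{T}}
\def\Hh{\mathcal{H}}
\def\ep{\varepsilon}
\def\one{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Optimal partitions at high frequency]{Soap films and honeycombs as limits of optimal partitions involving many Laplacian eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

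\begin{abstract}
Let $\Omega\subset\R^N$ be a bounded Lipschitz domain and $p>0$. We determine, as $k\to\infty$, the shape of the partitions of $\Omega$ into $m$ arbitrary open sets which minimize
\[
\sum_{i=1}^m\sum_{j=1}^k\lambda_j(\omega_i)^p .
\]
They converge to partitions of least perimeter into equal volumes, and the optimal cost obeys a two-term law with an explicit constant. In the plane we prove that the hexagonal honeycomb is optimal for the sum of the first $k$ eigenvalues, as $m\to\infty$, up to an error $o(k^{3/2})$, which is smaller than the first term that depends on the shape. Both results rest on a sharp inequality: among all walls which close a waveguide, however rough, the flat one removes on average the fewest eigenvalues below a given energy.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge2$, be a bounded Lipschitz domain, and denote by $\Peh_m(\Omega)$ the family of $m$-tuples $\omega=(\omega_1,\dots,\omega_m)$ of pairwise disjoint open subsets of $\Omega$. Fix $p>0$ and positive integers $a_1,\dots,a_m$, and put $a=a_1+\dots+a_m$. We are concerned with the shape, for large $k$, of the solutions of
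\begin{equation}\label{eq:OPP}
\inf_{\omega\in\Peh_m(\Omega)}\Phi_k(\omega),\qquad \Phi_k(\omega)=\sum_{i=1}^m\sum_{j=1}^{a_ik}\lambda_j(\omega_i)^p .
\end{equation}
Here $\lambda_j(G)$ is the $j$-th Dirichlet eigenvalue of $-\Delta$ in $G$, repeated according to multiplicity, and $\lambda_j(\emptyset)=+\infty$.

The local theory of such problems is well developed. After the work of Conti, Terracini and Verzini \cite{CTV} and of Caffarelli and Lin \cite{CL} on first eigenvalues, Ramos, Tavares and Terracini \cite{RTT} treated symmetric increasing functions of the first $k$ eigenvalues, as well as single higher eigenvalues. They found minimizers whose free boundary is a $C^{1,\alpha}$ hypersurface outside a set of dimension at most $N-2$. For symmetric functions, Tavares and Zilio \cite{TZ} extended the regularity to all minimizers. Much less is known about what the minimizers look like. They have been identified for the first eigenvalue in a few symmetric situations, see \cite{HHT,OV,Su}, while for higher eigenvalues the evidence is mainly numerical \cite{BBO}.

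A guess is provided by the second term in Weyl's law. Let $c_n$ be $(2\pi)^{-n}$ times the volume of the unit ball of $\R^n$.

\begin{theorem}[Frank, Larson, \cite{FL}]\label{thm:FL}
If $G\subset\R^N$ is a bounded Lipschitz open set, then as $\lambda\to\infty$
\[
\sum_j(\lambda-\lambda_j(G))_+=\frac{2c_N}{N+2}|G|\lambda^{\frac{N+2}2}-\frac{c_{N-1}}{2(N+1)}\Hh^{N-1}(\partial G)\lambda^{\frac{N+1}2}+o\big(\lambda^{\frac{N+1}2}\big).
\]
\end{theorem}

This suggests that the leading term of $\Phi_k$ fixes the volumes of the cells, and the next one minimizes their perimeter. However, the expansion is not uniform in $G$, and no regularity estimate for the minimizers is known to be uniform in $k$. Their free boundaries could fold or branch at the scale of the wavelength. The same difficulty arises for a single set of given volume. In that setting, Antunes and Freitas \cite{AF}, Larson \cite{La}, and Frank and Larson \cite{FL,FL2} identified asymptotic optimizers among rectangles, convex sets, or unions of convex sets. For a lattice model of segregated fermions, Freericks, Lieb and Ueltschi \cite{FLU} bounded the excess energy above and below by the perimeter, with different constants.

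We prove that the guess is correct, constant included, with no restriction on the cells.

\begin{definition}
A \emph{Caccioppoli partition} $E=(E_1,\dots,E_m)$ of $\Omega$ consists of disjoint subsets of finite perimeter covering $\Omega$ up to a null set. We write $\Per(E)=\frac12\sum_iP(E_i;\Omega)$ for the area of its interface, and $\omega^k\to E$ if $\sum_i|\omega_i^k\triangle E_i|\to0$. The \emph{least perimeter problem} associated with \eqref{eq:OPP} is
\begin{equation}\label{eq:per}
\mathfrak p=\min\Big\{\Per(E):\ |E_i|=\frac{a_i}{a}|\Omega|,\ i=1,\dots,m\Big\}.
\end{equation}
\end{definition}

Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $p>0$ and $\mu_k=\lambda_{ak}(\Omega)$. Then, as $k\to\infty$,
\begin{equation}\label{eq:main}
\inf_{\Peh_m(\Omega)}\Phi_k=\sum_{j=1}^{ak}\lambda_j(\Omega)^p+\Big(\frac{p\,c_{N-1}}{2p+N-1}\,\mathfrak p+o(1)\Big)\mu_k^{\,p+\frac{N-1}2}.
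\end{equation}
Moreover, let $\omega^k$ solve \eqref{eq:OPP}, or solve it up to an error $o(\mu_k^{p+(N-1)/2})$. Then every subsequence of $(\omega^k)$ has a further subsequence which converges to a solution of \eqref{eq:per}.
\end{theorem}

\begin{remark}
Each solved isoperimetric partition problem thus identifies the limit of a spectral one. For instance, let $\Omega$ be a disk, $m=3$ and $a_1=a_2=a_3$. By \cite{CR}, the optimal partitions converge, up to rotations, to three equal sectors, for every $p>0$. The proof of Theorem \ref{thm:main} uses no inequality of P\'olya or Berezin--Li--Yau type for the individual cells. This is why every exponent $p$ is allowed.
\end{remark}

Our second result concerns a large number of cells. Let $N=2$, let $H$ be the regular hexagon of unit area, and set
\[
\mathfrak L_{m,k}=\frac{|\Omega|}{m^2}\inf_{\omega\in\Peh_m(\Omega)}\sum_{i=1}^m\sum_{j=1}^k\lambda_j(\omega_i),\qquad \Lambda_k=\sum_{j=1}^k\lambda_j(H).
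\]
The honeycomb conjecture of Caffarelli and Lin \cite{CL} states that $\mathfrak L_{m,1}\to\Lambda_1$ as $m\to\infty$; see \cite{BFVV} for the case of convex cells. We prove its analogue for large $k$, to second order and for arbitrary cells.

\begin{theorem}\label{thm:honey}
As $k\to\infty$,
\[
\Lambda_k-o(k^{3/2})\le\liminf_{m\to\infty}\mathfrak L_{m,k}\le\limsup_{m\to\infty}\mathfrak L_{m,k}\le\Lambda_k=2\pi k^2+\frac{8\sqrt\pi}{3}\sqrt[4]{12}\;k^{3/2}+o(k^{3/2}).
\]
\end{theorem}

\begin{remark}
The term $2\pi k^2$ is the same for all shapes of unit area, and the hexagon first appears in the coefficient of $k^{3/2}$. The limit in $m$ is taken first, as in \cite{CL}, so Theorem \ref{thm:honey} does not follow from Theorem \ref{thm:main} alone. We do not settle the conjecture for $k=1$.
\end{remark}

\section{Strategy of the proofs and intermediate results}

Let $\Nc_G(\lambda)$ be the number of Dirichlet eigenvalues of $G$ smaller than $\lambda$. We do not estimate the cells one at a time. Instead we study the \emph{spectral shift} of the whole partition,
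\[
\xi_\omega(\lambda)=\Nc_\Omega(\lambda)-\sum_{i=1}^m\Nc_{\omega_i}(\lambda),
\]
which is nonnegative by the min-max principle. For a small wavelength $h>0$, define the measures on $[0,\infty)$
\[
\nu_{h,\omega}=h^{N-1}\xi_\omega(\lambda/h^2)\,d\lambda,\qquad \nu_*=\tfrac12c_{N-1}\lambda^{\frac{N-1}2}\,d\lambda .
\]
We call $\omega$ \emph{polyhedral, with wall $K$}, if $\bigcup_i\omega_i=\Omega\setminus K$, where $K$ is a finite union of closed $(N-1)$-simplices and $\Hh^{N-1}(K\cap\partial\Omega)=0$.

\begin{theorem}\label{thm:gamma}
Let $h\to0$ along a sequence, let $\omega^h\in\Peh_m(\Omega)$, and write $\nu_h=\nu_{h,\omega^h}$.
\begin{enumerate}
\item[(i)] If $\nu_h(I)$ is bounded for one nonempty open interval $I\subset(0,\infty)$, then $\int(1+\lambda)^{-N-2}d\nu_h$ is bounded, and a subsequence of $(\omega^h)$ converges to a Caccioppoli partition.
\item[(ii)] If $\omega^h$ converges to a Caccioppoli partition $E$, then for every nonnegative $w\in C_c([0,\infty))$
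\[
\liminf_{h\to0}\int w\,d\nu_h\ge\Per(E)\int w\,d\nu_* .
\]
\item[(iii)] If $\omega$ is polyhedral with wall $K$, then $\int w\,d\nu_{h,\omega}\to\Hh^{N-1}(K\cap\Omega)\int w\,d\nu_*$ for every $w\in C_c([0,\infty))$.
\end{enumerate}
\end{theorem}

Since polyhedral partitions are dense, this says that the spectral shift in \emph{any} window of energies $\Gamma$-converges to the perimeter. For (i) we show that the shift in any window is comparable with a capacity of the free boundary. This capacity is a functional of the type of Modica--Mortola and Ambrosio--Tortorelli \cite{Mo,AT}.

The main point is the constant in (ii). It comes from the next inequality, which is not asymptotic in the energy.

\begin{theorem}\label{thm:wall}
Let $D\subset\R^{N-1}$ be a bounded open set and $Z_L=D\times(-L,L)$. Let $A,B$ be disjoint open subsets of $D\times\R$ with $A\supset D\times(-\infty,-b_0)$ and $B\supset D\times(b_0,\infty)$ for some $b_0>0$. Then, for all $\lambda>0$ outside a countable set,
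\begin{equation}\label{eq:wall}
\liminf_{S\to\infty}\frac1S\int_0^S\big(\Nc_{Z_L}(\lambda)-\Nc_{(A\cup B)\cap Z_L}(\lambda)\big)\,dL\ \ge\ \frac12\,\Nc_D(\lambda).
\end{equation}
\end{theorem}

Separation of variables shows that equality holds for the flat wall $D\times\{0\}$. The reason for \eqref{eq:wall} is a symmetry. A separating wall cannot detect a change of sign on one of its sides. If we close the guide into a loop, periodic and antiperiodic conditions therefore give the same spectrum. Without the wall, the two counting functions differ by one in each propagating mode, and we arrange that all these differences have the same sign.

For a single mode this is the classical interlacing of the Dirichlet, periodic and antiperiodic eigenvalues of Hill's equation. The averaging we use is a matrix version of the spectral averaging of Birman and Solomyak \cite{BS}. The argument was suggested by the Birman--Krein formula \cite{BK}, since the scattering phases of a wall with no transmission come in pairs differing by $\pi$.

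Finally, let us indicate a limit of the method. An average over energies is essential, because it makes the problem local. We make no claim about the cost $\sum_i\lambda_k(\omega_i)$ of \cite{RTT}, for which long billiard trajectories may affect the second term.

\medskip
\noindent\textbf{Notation.} $H_G$ is the Dirichlet Laplacian of $G$, $S^r$ is the open $r$-neighbourhood of a set $S$, and $\ind$ is the number of negative eigenvalues of a matrix or quadratic form. We write $\langle f\rangle=\lim_{S\to\infty}\frac1S\int_0^Sf$.

Section \ref{sec:cap} contains the proof of Theorem \ref{thm:gamma}(i), Section \ref{sec:wall} that of Theorem \ref{thm:wall}, and Section \ref{sec:gamma} the rest of Theorem \ref{thm:gamma}. The main theorems are deduced in Section \ref{sec:end}.

\section{The spectral shift and the capacity of the free boundary. Compactness}\label{sec:cap}

\subsection{A two-sided estimate on the torus}

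For an open subset $G$ of $\T=(\R/\ell\mathbb Z)^N$, set
\[
\Cc_h(G)=\min_{v\in H^1_0(G)}\int_\T\Big(h|\nabla v|^2+\frac{(1-v)^2}h\Big)dx,\qquad \nu_h^G=h^{N-1}(\Nc_\T-\Nc_G)(\lambda/h^2)\,d\lambda .
\]

\begin{proposition}\label{prop:cap}
Let $I\subset(0,\infty)$ be a nonempty open interval. There are $C,c,h_0>0$, depending only on $N$ and $I$, such that for $h\le h_0\ell$ and every open $G\subset\T$
\[
\int(1+\lambda)^{-N-2}\,d\nu_h^G\le C\,\Cc_h(G),\qquad \nu_h^G(I)\ge c\,\Cc_h(G).
\]
\end{proposition}

\begin{proof}
By scaling we may take $h=1$ and $\ell$ large. Write $\Cc=\Cc_1(G)$. Let $R_0=(H_\T+1)^{-1}$, and let $R_1=(H_G+1)^{-1}$, extended by zero on $L^2(\T\setminus G)$. Put $V=R_0-R_1$ and $R_s=R_0-sV$ for $0\le s\le1$.

\emph{Step 1.} The function $R_1f$ is the $H^1$-orthogonal projection of $R_0f$ onto $H^1_0(G)$. Hence
\[
(f,Vf)=\dist_{H^1}(R_0f,H^1_0(G))^2 .
\]
In particular $0\le V\le1$ and $0\le R_s\le R_0\le1$. Let $e_\eta=\ell^{-N/2}e^{i\eta\cdot x}$ be the Fourier basis. Multiplication by $e^{\pm i\eta\cdot x}$ preserves $H^1_0(G)$ and has norm at most $1+|\eta|$ on $H^1(\T)$. Since $\Cc=\dist_{H^1}(1,H^1_0(G))^2$, we obtain
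\begin{equation}\label{eq:diag}
(1+|\eta|)^{-6}\,\Cc\le\ell^N(e_\eta,Ve_\eta)\le2\,\Cc .
\end{equation}

\emph{Step 2.} Let $M=N+1$. Fix a smooth $g\not\equiv0$, with $0\le g\le1$ and compact support in $\{(1+\lambda)^{-1}:\lambda\in I\}$. As $g$ is Lipschitz and vanishes near $0$, there is $c>0$ such that
\[
x^M-y^M-My^{M-1}(x-y)\ge c\,(g(x)-g(y))^2\qquad\text{for }x,y\in[0,1].
\]
We argue as in Klein's inequality. Take for $x$ an eigenvalue of $R_s$, with eigenfunction $\varphi$ from an orthonormal eigenbasis, and $y=(1+|\eta|^2)^{-1}$. Multiply by $|(\varphi,e_\eta)|^2$ and sum over $\varphi$ and $\eta$. The sums converge absolutely because $R_0^{M-1}$ is of trace class. Using \eqref{eq:diag}, we find
\begin{equation}\label{eq:klein}
\Tr R_0^M-\Tr R_s^M+c\,\|g(R_s)-g(R_0)\|_{HS}^2\le Ms\Tr(R_0^{M-1}V)\le Cs\,\Cc .
\end{equation}
Here $\Tr R_0^M-\Tr R_s^M\ge0$ by min-max. For $s=1$ this difference equals $M\int(1+\lambda)^{-M-1}d\nu_1^G$, which proves the first inequality.

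\emph{Step 3.} Let $\Psi(y)=\int_0^yg^2$. Differentiating the finitely many eigenvalues of $R_s$ which contribute to $\Tr\Psi(R_s)$, we get
\[
\nu_1^G(I)\ge\int\frac{g((1+\lambda)^{-1})^2}{(1+\lambda)^2}\,d\nu_1^G=\Tr\Psi(R_0)-\Tr\Psi(R_1)=\int_0^1\|V^{1/2}g(R_s)\|_{HS}^2\,ds .
\]
By \eqref{eq:diag}, $\|V^{1/2}g(R_0)\|_{HS}\ge c_*\Cc^{1/2}$ for large $\ell$, where $c_*=c_*(N,I)>0$. Then \eqref{eq:klein} and $\|V\|\le1$ give
\[
\|V^{1/2}g(R_s)\|_{HS}\ge(c_*-C\sqrt s)\,\Cc^{1/2}.
\]
Integrating over a fixed small interval $0<s<s_0$ proves the second inequality.
\end{proof}

\subsection{Compactness of partitions}

\begin{corollary}\label{coro:comp}
There are $C,h_1>0$, depending only on $\Omega$ and $I$, with the following property. Let $h\le h_1$, let $\omega$ have any number of cells, and put $\kappa=C(1+\nu_{h,\omega}(I))$. Then $\int(1+\lambda)^{-N-2}d\nu_{h,\omega}\le\kappa$, and there are $\phi_i\in W^{1,1}(\R^N)$ such that
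\begin{equation}\label{eq:BV}
0\le\phi_i\le\one_{\omega_i},\qquad \sum_i\int|\nabla\phi_i|\le\kappa,\qquad |\Omega|-\sum_i\int\phi_i\le h\kappa .
\end{equation}
\end{corollary}

\begin{proof}
We may assume that $I$ is bounded. Place $\overline\Omega$ in a large torus. Let $G_0=\T\setminus\partial\Omega$ and $G=(\T\setminus\overline\Omega)\cup\bigcup_i\omega_i$, so that $\nu_h^G=\nu_{h,\omega}+\nu_h^{G_0}$. The test function $\min\{1,\dist(\cdot,\partial\Omega)/h\}$ shows that $\Cc_h(G_0)\le C$. Proposition \ref{prop:cap}, applied to $G_0$ and then to $G$, gives $\Cc_h(G)\le C(1+\nu_{h,\omega}(I))$ and the first claim.

Let $v$ attain $\Cc_h(G)$. By truncation, $0\le v\le1$. Since $v\one_{\omega_i}\in H^1_0(\omega_i)$, the functions $\phi_i=(2v-v^2)\one_{\omega_i}$ belong to $W^{1,1}(\R^N)$. They satisfy
\[
\sum_i\int|\nabla\phi_i|\le\int_\T2(1-v)|\nabla v|\le\Cc_h(G),\qquad |\Omega|-\sum_i\int\phi_i=\int_\Omega(1-v)^2\le h\,\Cc_h(G).\qedhere
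\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(i)]
By \eqref{eq:BV} the $\phi_i$ are bounded in $BV$, while $\|\one_{\omega_i^h}-\phi_i\|_{L^1}\to0$ and $|\Omega\setminus\bigcup_i\omega^h_i|\to0$. Along a subsequence, the $\phi_i$ therefore converge in $L^1$ to the characteristic functions of a Caccioppoli partition.
\end{proof}

\section{A flat wall has the least spectral shift}\label{sec:wall}

We begin with the averaging lemma.

\begin{lemma}\label{lem:av}
Let $C(z)$ be a meromorphic function on $\mathbb C$ whose values are complex symmetric matrices, real for real $z$. Assume that $C$ is holomorphic, with $\im C(z)$ negative definite, for $\im z>0$. Assume also that $C(z)\to-i\,\mathrm{Id}$ as $\im z\to+\infty$, uniformly in $\operatorname{Re}z$. Then, for every real symmetric matrix $M$, the mean $\langle\ind(M+C(\cdot))\rangle$ exists and depends only on $M$.
\end{lemma}

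\begin{proof}
For $\im z>0$ the eigenvalues of $M+C(z)$ lie in the open lower half-plane. Choose there the logarithm with imaginary part in $(-\pi,0)$. Then
\[
\Theta(z)=-\frac1\pi\im\Tr\log(M+C(z))
\]
is bounded and harmonic. Outside a discrete set of real $s$, the matrix $M+C(s)$ is defined and invertible, and $\Theta(z)\to\ind(M+C(s))$ as $z\to s$. So $\Theta(\cdot+iy)$ is the convolution of $\ind(M+C(\cdot))$ with the Poisson kernel.

The averages over $(0,S)$ of a bounded function and of its convolution with a fixed probability density differ by $o(1)$ as $S\to\infty$. As $y\to\infty$, $\Theta(\cdot+iy)$ converges uniformly to $-\frac1\pi\im\Tr\log(M-i)$. This constant is therefore the mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wall}]
Write $x=(y,t)\in D\times\R$. Let $\chi_j$ be orthonormal Dirichlet eigenfunctions of $D$, with eigenvalues $\sigma_j$. Assume that $\lambda$ is none of the $\sigma_j$, and that $n=\Nc_D(\lambda)\ge1$, since otherwise there is nothing to prove. Put $\alpha_j=|\lambda-\sigma_j|^{1/2}$.

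\emph{Step 1: the quadratic forms.} Fix $b>b_0$ and a cutoff $\zeta\in C_c^\infty(-b,b)$ equal to $1$ near $[-b_0,b_0]$. Let $X$ be the space of restrictions to $Z_b$ of real functions in $H^1_0(D\times\R)$. Let $X'$ be its closed subspace defined by $\zeta(t)u\in H^1_0(A\cup B)$. For $u=\sum_ju_j(t)\chi_j(y)\in X$ set
\begin{gather*}
q(u)=\int_{Z_b}(|\nabla u|^2-\lambda u^2)+\sum_{j>n}\alpha_j\big(u_j(b)^2+u_j(-b)^2\big),\\
\beta u=\big(\sqrt{\alpha_j}\,u_j(b),\ \sqrt{\alpha_j}\,u_j(-b)\big)_{j\le n}\in\R^{2n}.
\end{gather*}
The form $q+(\lambda+1)\|\cdot\|_{L^2}^2$ is the square of an equivalent norm on $X$, and $X$ embeds compactly in $L^2$. For a real symmetric matrix $C$, let $\iota(C)$ and $\iota'(C)$ be the indices of $q(u)+C\beta u\cdot\beta u$ on $X$ and on $X'$. Clearly $\iota'(C)\le\iota(C)$.

When $\lambda$ varies between two consecutive $\sigma_j$, the space $Y=X'\cap\ker\beta$ does not change, and each eigenvalue of $q|_Y$ relative to $L^2$ is strictly decreasing. After discarding countably many $\lambda$, we may therefore assume that $q|_Y$ is nondegenerate. Then $X'$ is the direct sum of $Y$ and its $q$-orthogonal complement. The map $\beta$ is onto, so it identifies this complement with $\R^{2n}$. Hence, for some real symmetric matrix $M$,
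\begin{equation}\label{eq:schur}
\iota'(C)=\ind(q|_Y)+\ind(M+C)\qquad\text{for all }C.
\end{equation}

\emph{Step 2: removing the ends of the guide.} Let $L=b+s$, where $s>0$ and $\alpha_js\notin\pi\mathbb Z$ for $j\le n$. The space $\{u\in H^1_0(Z_L):u|_{Z_b}\in X'\}$ contains $H^1_0((A\cup B)\cap Z_L)$. It splits, orthogonally for $\int(|\nabla u|^2-\lambda u^2)$, into the functions vanishing on $Z_b$ and those solving $-\Delta u=\lambda u$ in the two ends $\{b<|t|<L\}$.

On the first summand the index is $2\sum_{j\le n}\lfloor\alpha_js/\pi\rfloor$. On the second, the $j$-th mode in each end has energy $\alpha_j\cot(\alpha_js)u_j(\pm b)^2$ if $j\le n$, and $\alpha_j\coth(\alpha_js)u_j(\pm b)^2$ if $j>n$. Let $C^0(s)$ be the diagonal matrix with the entries $\cot(\alpha_js)$, each repeated twice. Since $\coth\ge1$,
\begin{equation}\label{eq:ends}
\Nc_{(A\cup B)\cap Z_L}(\lambda)\le2\sum_{j\le n}\Big\lfloor\frac{\alpha_js}\pi\Big\rfloor+\iota'(C^0(s)).
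\end{equation}

\emph{Step 3: closing the guide into a loop.} Put $\varphi_j=z-2b\alpha_j$. Let $C^\pm(z)$ be the block diagonal matrix whose $j$-th block is
\[
\begin{pmatrix}\cot\varphi_j&\mp1/\sin\varphi_j\\ \mp1/\sin\varphi_j&\cot\varphi_j\end{pmatrix}.
\]
This block has constant real eigenvectors, and eigenvalues $\cot(\varphi_j/2)$ and $-\tan(\varphi_j/2)$. So $C^0$, $C^+$ and $C^-$ all satisfy the assumptions of Lemma \ref{lem:av}, and \eqref{eq:schur} yields
\begin{equation}\label{eq:same}
\langle\iota'(C^0)\rangle=\langle\iota'(C^+)\rangle .
\end{equation}
The map $u\mapsto(\one_A-\one_B)u$ is an involution of $X'$. It preserves $q$ and each $u_j(-b)$, and changes the sign of each $u_j(b)$. Hence, for real $z$,
\begin{equation}\label{eq:sign}
\iota'(C^+(z))=\iota'(C^-(z))\le\min\{\iota(C^+(z)),\iota(C^-(z))\}.
\end{equation}

\emph{Step 4: computation without the wall.} Take $z$ real and so large that all $\varphi_j>0$, with $z,\varphi_j\notin\pi\mathbb Z$. On $X$ the modes decouple, and those with $j>n$ give positive forms. For $j\le n$, the boundary term defined by $C^\pm(z)$ equals $\int(v'^2-\alpha_j^2v^2)$, where $v$ solves $-v''=\alpha_j^2v$ on an interval of length $\varphi_j/\alpha_j$ with end values $u_j(b)$ and $\pm u_j(-b)$.

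Attach this interval to $(-b,b)$. The total length is $z/\alpha_j$. Splitting as in Step 2, we see that the $j$-th mode has index $n^\pm(z)-\lfloor\varphi_j/\pi\rfloor$. Here $n^\pm(z)$ counts the periodic, respectively antiperiodic, eigenvalues below $\alpha_j^2$ on an interval of length $z/\alpha_j$:
\[
n^+(z)=\#\{l\in\mathbb Z:|2\pi l|<z\},\qquad n^-(z)=\#\{l\in\mathbb Z:|2\pi l+\pi|<z\}.
\]
These numbers do not depend on $j$, and the smaller of the two is $\lfloor z/\pi\rfloor$. The right-hand side of \eqref{eq:sign} is therefore
\[
\sum_{j\le n}\Big(\Big\lfloor\frac z\pi\Big\rfloor-\Big\lfloor\frac{z-2b\alpha_j}\pi\Big\rfloor\Big).
\]
Taking means and using \eqref{eq:same}, we get $\langle\iota'(C^0)\rangle\le\sum_{j\le n}2b\alpha_j/\pi$.

Finally, $\Nc_{Z_L}(\lambda)=\sum_{j\le n}\lfloor2\alpha_j(b+s)/\pi\rfloor$ for almost every $s$. The function $\lfloor2\alpha_j(b+s)/\pi\rfloor-2\lfloor\alpha_js/\pi\rfloor$ of $s$ has mean $2b\alpha_j/\pi+\frac12$. By \eqref{eq:ends}, the left-hand side of \eqref{eq:wall} is at least $n/2$.
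\end{proof}

\section{The limit of the spectral shift as $h\to0$}\label{sec:gamma}

\subsection{Localization}

We use finite propagation speed, as in \cite{CGT}. Call $w$ \emph{admissible} if $w(\tau^2)=W(\tau)$, where $W\ge0$ is even and $\widehat W\in C_c^\infty(-T,T)$ for some $T$.

Let $w\in C_c([0,\infty))$ be nonnegative. Convolving $w(\tau^2)$ with an even, nonnegative approximate identity whose Fourier transform is in $C_c^\infty$, we obtain admissible $w_l$ such that
\begin{equation}\label{eq:dense}
\sup_{\lambda\ge0}\,(1+\lambda)^{N+2}|w_l(\lambda)-w(\lambda)|\to0 .
\end{equation}
In particular, there is an admissible weight which is at least $1$ on $[0,1]$.

Fix an admissible $w$, and let $F(\tau)=\int_{\tau^2}^\infty w=\int_\tau^\infty2sW(s)\,ds$. This is an even Schwartz function with $\widehat F\in C_c^\infty(-T,T)$. Let $e_G(x)$ be the diagonal of the kernel of $F(h\sqrt{H_G})$, extended by zero outside $G$. For bounded $G$ put
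\[
\Tc(G)=\int e_G\,dx=\int_0^\infty w(\lambda)\,\Nc_G(\lambda/h^2)\,d\lambda .
\]
Then $\Tc$ is increasing under inclusion and additive on disjoint open sets, and
\[
\int w\,d\nu_{h,\omega}=h^{N-1}\Big(\Tc(\Omega)-\Tc\Big(\bigcup_i\omega_i\Big)\Big).
\]

\begin{lemma}\label{lem:loc}
We have $0\le e_G\le Ch^{-N}$ with $C=C(N,w)$, and $e_G(x)$ depends only on $G\cap B_{Th}(x)$. Consequently, for bounded open $G$ and closed sets $S,K$,
\begin{gather}
\Tc(G)-\Tc(G\setminus S)\le Ch^{-N}|G\cap S^{Th}|,\label{eq:cut}\\
\Tc(G)-\Tc(G\setminus K)=\Tc(G\setminus S)-\Tc(G\setminus(S\cup K))\quad\text{if }\dist(S,K)\ge2Th.\label{eq:far}
\end{gather}
\end{lemma}

\begin{proof}
The Dirichlet heat kernel is at most the free one. So the spectral projection of $H_G$ below $\lambda$ has diagonal at most $e\,(\lambda/4\pi)^{N/2}$, and the bound on $e_G$ follows.

Next, $F(h\sqrt{H_G})=\frac1{2\pi}\int\widehat F(t)\cos(th\sqrt{H_G})\,dt$. By the energy inequality, which holds in $H^1_0$ of any open set, waves have speed at most one. For $t\in\operatorname{supp}\widehat F$, a wave starting close to $x$ thus remains in a compact subset of $B_{Th}(x)$ up to time $|t|h$. By uniqueness, it is the same for any two open sets which agree in this ball.

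Now \eqref{eq:cut} follows because $e_G=e_{G\setminus S}$ outside $S^{Th}$. For \eqref{eq:far}, note that each ball $B_{Th}(x)$ misses $S$ or $K$, so the corresponding identity for the densities holds pointwise.
\end{proof}

\begin{corollary}\label{coro:wall}
In the setting of Theorem \ref{thm:wall}, if $L\ge b_0+2Th$, then
\[
\Tc(Z_L)-\Tc((A\cup B)\cap Z_L)\ge\frac12\int_0^\infty w(\lambda)\,\Nc_D(\lambda/h^2)\,d\lambda .
\]
\end{corollary}

\begin{proof}
By \eqref{eq:far}, applied in a longer cylinder with $S=\overline D\times\{\pm L\}$, the left-hand side does not depend on $L\ge b_0+2Th$. Average it over $L$, and apply Fatou's lemma and \eqref{eq:wall}.
\end{proof}

\subsection{The sharp lower bound}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(ii)]
We may assume that $w\not\equiv0$ and that the lower limit is a finite limit. By part (i) and \eqref{eq:dense}, it then suffices to treat admissible $w$. Fix $0<\ep<1/10$. Below, $C$ is independent of $\ep$ and $h$.

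\emph{Step 1: covering the interface.} Let $\Sigma=\Omega\cap\bigcup_i\partial^*E_i$, so that $\Hh^{N-1}(\Sigma)=\Per(E)$. At almost every point of $\Sigma$, this set has density one and some $E_i$ blows up to a half-space \cite[Theorems 3.59 and 4.17]{AFP}. By the Vitali--Besicovitch theorem there are finitely many disjoint closed balls in $\Omega$, of radii $r_l$, such that
\begin{equation}\label{eq:cover}
\Big|\sum_l|B^{N-1}_{r_l}|-\Per(E)\Big|\le\ep ,
\end{equation}
where $B_r^{N-1}$ is the ball of radius $r$ in $\R^{N-1}$. They can be chosen so that for each of them, say $B_r$, there are an index $i$ and orthonormal coordinates $(y,t)$ at its centre with
\[
|(E_i\triangle\{t<0\})\cap B_r|\le\ep^2r^N .
\]

In such a ball put $D=\{|y|<(1-\ep)r\}$ and $Z=D\times(-4\ep r,4\ep r)\Subset B_r$. Let $U=\omega_i^h$, and let $U'$ be the union of the other cells. For small $h$,
\[
|U\cap B_r\cap\{t>0\}|+|U'\cap B_r\cap\{t<0\}|\le2\ep^2r^N .
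\]
By Fubini's theorem there is $b_0\in(\ep r,2\ep r)$, depending on $h$, such that
\begin{equation}\label{eq:slice}
|U\cap B_r\cap\{|t-b_0|<Th\}|+|U'\cap B_r\cap\{|t+b_0|<Th\}|\le4Th\,\ep r^{N-1}.
\end{equation}

\emph{Step 2: cutting.} In each ball, remove $\overline D\times\{b_0\}$ from $U$ and $\overline D\times\{-b_0\}$ from $U'$. Remove also the lateral surface $\Gamma=\partial D\times[-4\ep r,4\ep r]$ from all the cells. Let $G=\bigcup_i\omega_i^h$, and let $G_1$ be what remains of $G$.

We apply \eqref{eq:cut} to each cell separately. By \eqref{eq:slice} and the bound $|\Gamma^{Th}|\le Ch\ep r^{N-1}$, valid for small $h$,
\begin{equation}\label{eq:loss}
\Tc(G)-\Tc(G_1)\le C\ep h^{1-N}\sum_lr_l^{N-1}\le C\ep h^{1-N}.
\end{equation}

\emph{Step 3: erasing the other walls.} In each ball define the disjoint open sets
\begin{align*}
A&=\big(D\times(-\infty,-b_0)\big)\cup\big(U\cap(D\times(-\infty,b_0))\big),\\
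B&=\big(D\times(b_0,\infty)\big)\cup\big(U'\cap(D\times(-b_0,\infty))\big),
\end{align*}
and put $K=(D\times\R)\setminus(A\cup B)\subset D\times[-b_0,b_0]$. The set $\Gamma\cup K$ is compact. It is disjoint from $G_1$: a point of $G_1$ in $D\times[-b_0,b_0]$ either lies in $U$ and has $t<b_0$, or lies in $U'$ and has $t>-b_0$.

We restore the index $l$ and set $O=\Omega\setminus\bigcup_l\Gamma_l$. By monotonicity,
\[
\Tc(\Omega)-\Tc(G_1)\ge\Tc(O)-\Tc\Big(O\setminus\bigcup_lK_l\Big).
\]
By \eqref{eq:far}, for small $h$ the right-hand side does not change if we remove the two lids of every $Z_l$ from both sets. This disconnects the cylinders from the rest of $O$. The right-hand side therefore equals $\sum_l(\Tc(Z_l)-\Tc(Z_l\setminus K_l))$.

Corollary \ref{coro:wall} and \eqref{eq:loss} now give
\[
\int w\,d\nu_h\ge\frac12\sum_l\int_0^\infty w(\lambda)\,h^{N-1}\Nc_{D_l}(\lambda/h^2)\,d\lambda-C\ep .
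\]
By Weyl's law for $D_l$ and Fatou's lemma, $\liminf\int w\,d\nu_h\ge\sum_l|D_l|\int w\,d\nu_*-C\ep$. Letting $\ep\to0$ and using \eqref{eq:cover}, we conclude.
\end{proof}

\subsection{Polyhedral partitions}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(iii)]
Let $w$ be admissible, and let $f$ be the convolution kernel of $F(\sqrt{-\Delta})$ in $\R^N$. It is supported in $B_T$. By odd reflection, removing the hyperplane $\{t=0\}$ from $\R^N$ lowers the density at $(y,t)$ by $h^{-N}f(0,2t/h)$. The integral of this quantity over $t\in\R$ is
\[
\frac{h^{1-N}}{2(2\pi)^{N-1}}\int_{\R^{N-1}}F(|\eta|)\,d\eta=h^{1-N}\int w\,d\nu_* .
\]

Let $S$ consist of $K\cap\partial\Omega$ and of the points of $K$ near which $K$ does not coincide with a hyperplane. This is a compact $\Hh^{N-1}$-null set. Fix $\delta>0$. For small $h$, Lemma \ref{lem:loc} shows that $e_\Omega-e_{\Omega\setminus K}$ vanishes outside $K^{Th}$, and is given by the flat formula on $(\Omega\cap K^{Th})\setminus S^\delta$. The remaining points contribute at most $Ch^{1-N}(\Hh^{N-1}(K\cap S^{2\delta})+o(1))$ to its integral.

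Letting $h\to0$ and then $\delta\to0$ proves the claim for admissible $w$. In particular the assumption of part (i) holds, and the general case follows from \eqref{eq:dense}.
\end{proof}

\section{Back to the initial problem. Proofs of the main theorems}\label{sec:end}

\subsection{Preliminaries}

For nonempty bounded open $G$ we have $\sum_{j\le n}\lambda_j(G)^p=\int_0^\infty p\lambda^{p-1}(n-\Nc_G)_+\,d\lambda$. Hence, for every $\mu>0$,
\begin{equation}\label{eq:leg}
\sum_{j\le n}\lambda_j(G)^p=n\mu^p-\int_0^\mu p\lambda^{p-1}\Nc_G\,d\lambda+\Pi(G,n,\mu),
\end{equation}
where
\[
\Pi(G,n,\mu)=\int_0^\mu p\lambda^{p-1}(\Nc_G-n)_+\,d\lambda+\int_\mu^\infty p\lambda^{p-1}(n-\Nc_G)_+\,d\lambda\ge0 .
\]
Note that $\Pi(G,n,\lambda_n(G))=0$.

Suppose that $|G\cap(\partial G)^r|\le Cr$ for all $r>0$. Then Courant's estimate holds, see \cite{NS}:
\begin{equation}\label{eq:courant}
\Nc_G(\lambda)=c_N|G|\lambda^{N/2}+O(\lambda^{(N-1)/2}\log\lambda).
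\end{equation}
If in addition $n=c_N|G|\mu^{N/2}+O(\mu^{(N-1)/2}\log\mu)$, then the integrands in $\Pi$ vanish unless $|\lambda-\mu|\le C\mu^{1/2}\log\mu$. In that range $|\Nc_G-n|\le C\mu^{(N-1)/2}\log\mu$. Therefore
\begin{equation}\label{eq:small}
\Pi(G,n,\mu)=O(\mu^{p+N/2-1}\log^2\mu)=o(\mu^{p+(N-1)/2}).
\end{equation}

\begin{lemma}\label{lem:poly}
Let $E$ be a Caccioppoli partition with cells of positive measure. Then $E$ is the limit of polyhedral partitions $\omega^l$, with walls $K_l$, such that $|\omega^l_i|=|E_i|$ and $\limsup_l\Hh^{N-1}(K_l\cap\Omega)\le\Per(E)$.
\end{lemma}

\begin{proof}
Apart from the condition on the volumes, this is the density theorem for polyhedral partitions, see \cite[Lemma 3.1]{Ba} and \cite[Section 2]{BCG}.

To correct the volumes, choose disjoint cubes $Q_i\Subset\Omega$ of small side $\rho$, centred at density points of the $E_i$. For large $l$, more than half of $Q_i$ lies in $\omega_i^l$, and all errors in volume are less than $\rho^N/2$. A cell which is too large can pass its excess to the cells which are too small, by giving up its portions in at most $m$ concentric cubical shells inside $Q_i$. This adds at most $2Nm^2\rho^{N-1}$ to the wall. We conclude by letting $\rho\to0$ along a diagonal sequence.
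\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $h=\mu_k^{-1/2}$, and write
\[
\gamma=\int_0^1p\lambda^{p-1}d\nu_*=\frac{p\,c_{N-1}}{2p+N-1},\qquad \mathcal E_k(\omega)=\mu_k^{-p-\frac{N-1}2}\Big(\Phi_k(\omega)-\sum_{j\le ak}\lambda_j(\Omega)^p\Big).
\]
Applying \eqref{eq:leg} to $\Omega$ and to each cell, we obtain the identity
\begin{equation}\label{eq:excess}
\mathcal E_k(\omega)=\int_0^1p\lambda^{p-1}\,d\nu_{h,\omega}+\mu_k^{-p-\frac{N-1}2}\sum_i\Pi(\omega_i,a_ik,\mu_k).
\end{equation}

\emph{Step 1: upper bound.} Let $\omega$ be polyhedral with wall $K$ and $|\omega_i|=a_i|\Omega|/a$. Estimate \eqref{eq:courant} applies to $\Omega$ and to every $\omega_i$. By \eqref{eq:small}, the last term of \eqref{eq:excess} tends to zero.

By Theorem \ref{thm:gamma}(iii),
\[
\int_0^\mu\xi_\omega\,d\lambda=\big(\Hh^{N-1}(K\cap\Omega)+o(1)\big)\nu_*([0,\mu])\qquad\text{as }\mu\to\infty .
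\]
Since $\xi_\omega$ vanishes near $0$, an integration by parts shows that the first term of \eqref{eq:excess} tends to $\gamma\Hh^{N-1}(K\cap\Omega)$. Lemma \ref{lem:poly} then gives $\limsup_k\inf\mathcal E_k\le\gamma\mathfrak p$.

\emph{Step 2: lower bound.} Let $\omega^k$ be as in the statement, so that $\limsup\mathcal E_k(\omega^k)\le\gamma\mathfrak p$. Consider any subsequence. By \eqref{eq:excess} and Theorem \ref{thm:gamma}(i), a further subsequence converges to a Caccioppoli partition $E$. Approximating $p\lambda^{p-1}\one_{(0,1)}$ from below and using Theorem \ref{thm:gamma}(ii), we get
\begin{equation}\label{eq:liminf}
\gamma\Per(E)\le\liminf\mathcal E_k(\omega^k)\le\limsup\mathcal E_k(\omega^k)\le\gamma\mathfrak p .
\end{equation}

\emph{Step 3: the volumes.} For $t>0$ we have $h^N\Tr e^{-th^2H_{\omega_i^k}}\le(4\pi t)^{-N/2}|\omega^k_i|$. The sum over $i$ of the left-hand sides is
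\[
h^N\Tr e^{-th^2H_\Omega}-h\int te^{-t\lambda}\,d\nu_{h,\omega^k}.
\]
By Weyl's law and Theorem \ref{thm:gamma}(i), this tends to $(4\pi t)^{-N/2}|\Omega|$. Hence the $i$-th term tends to $(4\pi t)^{-N/2}|E_i|$. The continuity theorem for Laplace transforms gives
\[
h^N\Nc_{\omega_i^k}(\lambda/h^2)\to c_N|E_i|\lambda^{N/2}\qquad\text{for all }\lambda>0 .
\]
On the other hand, $h^Na_ik\to c_Na_i|\Omega|/a$. If $|E_i|>a_i|\Omega|/a$ for some $i$, it follows that $\Pi(\omega_i^k,a_ik,\mu_k)\ge c\mu_k^{p+N/2}$ for large $k$. This contradicts \eqref{eq:excess} and the boundedness of $\mathcal E_k(\omega^k)$.

As the $|E_i|$ add up to $|\Omega|$, the partition $E$ is admissible in \eqref{eq:per}. By \eqref{eq:liminf} it is a minimizer, and $\mathcal E_k(\omega^k)\to\gamma\mathfrak p$. The subsequence was arbitrary, so \eqref{eq:main} follows. \qed

\subsection{Proof of Theorem \ref{thm:honey}}

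Here $N=2$ and $p=1$, so that $\nu_*((0,1))=1/(3\pi)$. We use two known results.

The first is the theorem of Hales \cite[Theorem 2]{Ha}. If $E_1,\dots,E_n\subset\R^2$ are disjoint bounded sets of finite perimeter, then
\[
\Hh^1\Big(\bigcup_i\partial^*E_i\Big)\ge\sqrt[4]{12}\,\sum_i\min\{1,|E_i|\}.
\]
The second is the Berezin--Li--Yau inequality \cite{LY} for bounded open $G\subset\R^2$, in its two equivalent forms
\begin{equation}\label{eq:LY}
\sum_{j\le k}\lambda_j(G)\ge\frac{2\pi k^2}{|G|},\qquad \int_0^\mu\Nc_G\,d\lambda\le\frac{\mu^2}{8\pi}|G|.
\end{equation}

\begin{lemma}\label{lem:square}
Let $Q$ be an open square of side $R$, let $\ep>0$, and put
\[
J=\sqrt[4]{12}\,(1+\ep)^{-1/2}R^2-5R .
\]
There is $\mu_0=\mu_0(R,\ep)$ such that, for $\mu\ge\mu_0$, every partition $\omega$ of $Q$ into any number of cells of area at most $1+\ep$ satisfies
\[
\int_0^\mu\xi_\omega\,d\lambda\ge\frac{J}{3\pi}\,\mu^{3/2}.
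\]
\end{lemma}

\begin{proof}
Otherwise there are $h\to0$ and such partitions $\omega^h$ with $\nu_{h,\omega^h}((0,1))<J/(3\pi)$. Corollary \ref{coro:comp} applies with a fixed $\kappa$. By the H\"older and Sobolev inequalities, $\int\phi_i\le C|\omega_i^h|^{1/2}\int|\nabla\phi_i|$. So, by \eqref{eq:BV}, the cells of area at most $\eta$ have total area at most $(h+C\sqrt\eta)\kappa$. This is less than $1$ for a fixed small $\eta$ and all small $h$.

Replace these cells by their union, which does not change the spectral shift. We obtain at most $R^2/\eta+1$ cells, all of area at most $1+\ep$. By Theorem \ref{thm:gamma}(i) and (ii), a subsequence converges to a Caccioppoli partition $E$ of $Q$ with $|E_i|\le1+\ep$ and $\Per(E)\le J$. But Hales' theorem, after scaling, gives $\Per(E)+4R\ge\sqrt[4]{12}\,(1+\ep)^{-1/2}R^2=J+5R$, a contradiction.
\end{proof}

Let $\mu=4\pi k$. The perimeter of $H$ is $2\sqrt[4]{12}$. So Theorem \ref{thm:FL}, \eqref{eq:leg} and \eqref{eq:small} give
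\begin{equation}\label{eq:hex}
\Lambda_k=2\pi k^2+\frac{\sqrt[4]{12}}{3\pi}\mu^{3/2}+o(k^{3/2}),
\end{equation}
which is the expansion in the statement.

Let $\Omega_m$ be the dilate of $\Omega$ of area $m$. Then $m\,\mathfrak L_{m,k}$ is the infimum of $\Phi(\omega)=\sum_i\sum_{j\le k}\lambda_j(\omega_i)$ over $\Peh_m(\Omega_m)$. As $m\to\infty$, the set $\Omega_m$ contains $m$ disjoint regular hexagons of area $1-o(1)$. This proves $\limsup_m\mathfrak L_{m,k}\le\Lambda_k$.

For the lower bound, fix $\ep>0$, then $R$ so large that $J>0$, then $k$ with $\mu\ge\mu_0$. For large $m$ we need only consider partitions with $\Phi(\omega)\le m(\Lambda_k+1)$. By \eqref{eq:LY} and \eqref{eq:hex},
\[
\sum_i\frac{(|\omega_i|-1)^2}{|\omega_i|}\le\sum_i\frac1{|\omega_i|}-m\le Cmk^{-1/2}.
\]
Hence the cells of area greater than $1+\ep$ have total area at most $C_\ep mk^{-1/2}$.

Consider a grid $S$ of squares of side $R$. Call a square $Q$ \emph{good} if $Q\subset\Omega_m$ and $|\omega_i\cap Q|\le1+\ep$ for all $i$. A square inside $\Omega_m$ which is not good contains more than unit area of the large cells. So there are at least $m(R^{-2}-C_\ep k^{-1/2})-o(m)$ good squares.

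Let $G=\bigcup_i\omega_i$. Apply \eqref{eq:cut} with $h=\mu^{-1/2}$ and a fixed admissible weight which is at least $1$ on $[0,1]$. With an absolute constant $C$, we get
\[
\int_0^\mu\Nc_G\,d\lambda\le\sum_Q\int_0^\mu\Nc_{G\cap Q}\,d\lambda+C\mu^{3/2}\Big(\frac mR+o(m)\Big).
\]
By \eqref{eq:LY}, each term of the sum is at most $\mu^2|\Omega_m\cap Q|/(8\pi)$. For a good square, Lemma \ref{lem:square} and \eqref{eq:LY} applied to $Q$ improve this bound by $J\mu^{3/2}/(3\pi)$.

Finally, \eqref{eq:leg} gives $\Phi(\omega)\ge mk\mu-\int_0^\mu\Nc_G\,d\lambda$, and $k\mu-\mu^2/(8\pi)=2\pi k^2$. We conclude that
\[
\liminf_{m\to\infty}\mathfrak L_{m,k}\ge2\pi k^2+\mu^{3/2}\Big(\frac J{3\pi}\big(R^{-2}-C_\ep k^{-1/2}\big)-\frac CR\Big).
\]
Letting $k\to\infty$, then $R\to\infty$, and then $\ep\to0$, the last bracket tends to $\sqrt[4]{12}/(3\pi)$. Comparison with \eqref{eq:hex} completes the proof. \qed

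\end{document}
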